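\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[A contracting norm for non-integer critical orders]{A contracting norm for critical points of non-integer order, with applications to Thurston rigidity and the lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
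We construct a norm on vector fields on finite subsets of the real line which is uniformly equivalent to the Teichm\"uller norm and is strictly contracted under pullback by $x\mapsto(\sgn x)^n|x|^\ell$, for every integer $n\ge3$ and every real $\ell$ with $|\ell-n|\le\eps(n-2)$. The constant $\eps>0$ is absolute. Pullback by $x^2$ does not expand the norm.

For arbitrary compositions of such maps, and {\em all} critically finite combinatorics, we obtain Thurston rigidity, global convergence of Thurston's algorithm, the lifting property of Levin, Shen and van Strien, and positive transversality. We also obtain Sullivan's pullback argument for quasisymmetric maps. In particular these results hold for $|x|^\ell+c$ when $\ell$ lies in a fixed neighbourhood of $\{4,6,8,\dots\}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our subject is the rigidity of interval maps whose critical points have non-integer order. For the family $x^2+c$, a periodic kneading sequence determines the parameter, the critical relation unfolds transversally, and the entropy is monotone \cite{MT,DH,Ts}. All three facts come from one source. Thurston's pullback map contracts the Teichm\"uller metric, because a Beltrami coefficient lifts through a branched covering without any change in its supremum norm. The same reason gives Sullivan's pullback argument \cite{Su}, and it works for any number of critical points.

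If $\ell$ is not an even integer, then $|x|^\ell+c$ does not extend to a branched covering of the plane, and there is no evident way to lift. Levin, Shen and van Strien \cite{LSvS} isolated a local substitute for contraction, the {\em lifting property}. It implies that the spectrum of the linearised pullback map lies in the closed unit disc. They left open whether it holds for non-integer $\ell$. They did prove it for large $\ell$ when the critical cycle has a bounded number of points to the left of $0$, with a threshold for $\ell$ depending on that bound \cite[Theorem A.1]{LSvS}.

Since then, Li, Lu and Wang \cite{LLW} have proved transversality for rational $\ell$ by an arithmetic argument. Monotonicity of entropy for all $\ell>1$ was announced in \cite{BR}. Smania \cite{Sm}, who also comments on that paper, proved monotonicity, positive transversality and density of hyperbolicity for $|x|^\ell+c$ with any $\ell>1$. His real argument excludes the eigenvalues in $[1,\infty)$ of the linearised pullback map. It does not provide a contraction, and it concerns a single critical point. In another direction, Cruz and Smania \cite{CS} and Gorbovickis and Yampolsky \cite{GY} treated renormalization for exponents close to even integers. They perturb from the integer case, with the combinatorics fixed or bounded.

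Here we restore the contraction itself on a set of exponents which does not depend on the combinatorics. Continuity in $\ell$ cannot give this, because the eigenvalues approach the unit circle as the period grows. Instead we change the norm. We replace the supremum of a Beltrami coefficient by the supremum of its mean squares with respect to a class of slowly varying weights. The new norm is equivalent to the old one, and coverings still do not expand it. But a real covering of degree at least three now yields a definite gain, unless the Beltrami coefficient is locally a pure radial stretch. A radial stretch lifts without loss for every real exponent. We show that the loss caused by changing the exponent is a small multiple of the gain.

\section{Statement of Results}

\subsection{Power maps and pullback of vector fields}
For an integer $n\ge2$ and a real number $\ell>1$ let
$$q_{n,\ell}(x)=(\sgn x)^n|x|^\ell .$$
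So $0$ is a turning point if $n$ is even, and an inflection point if $n$ is odd. Given $\eps>0$, we call $q=\pm q_{n,\ell}$ {\em admissible} if
\begin{equation}\label{adm}
|\ell-n|\le\eps(n-2).
\end{equation}
For $n=2$ this means that $q=\pm x^2$. The admissible orders of turning points include an interval around each of $4,6,8,\dots$, and these intervals eventually overlap.

Let $P\subset\R$ be finite. A {\em vector field} on $P$ is a function $v\colon P\to\R$. Let $\mathcal Q(P)$ be the space of real integrable quadratic differentials
$$\varphi(z)=\sum_{x\in P}\frac{a_x}{z-x},\qquad a_x\in\R,\quad\sum a_x=\sum a_xx=0 .$$
Put $\langle v,\varphi\rangle=\sum a_xv(x)$ and
$$\|v\|_P^T=\sup\Big\{\langle v,\varphi\rangle:\ \varphi\in\mathcal Q(P),\ \int_\HH|\varphi|\le1\Big\},$$
where $\HH$ is the upper half-plane. Up to a universal factor, this is the Teichm\"uller norm of the deformation of $\C\setminus P$ given by $v$. It vanishes exactly when $v$ is affine. If $0\in P$, $q(P)\subset P'$ and $v$ is a vector field on $P'$, then its {\em pullback} is
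$$q^*v(0)=0,\qquad q^*v(x)=\frac{v(q(x))-v(0)}{q'(x)}\quad(x\in P\setminus\{0\}).$$

\subsection{Statement of the Main Theorem}
\begin{mtheorem}
There are absolute constants $\eps>0$ and $C_0\ge1$, and for each finite $P\subset\R$ a seminorm $\|\cdot\|_P$ on vector fields, with the following properties.
\begin{enumerate}
\item The seminorms are invariant under affine changes of coordinate and depend continuously on the points of $P$. They satisfy
$$C_0^{-1}\|v\|^T_P\le\|v\|_P\le\|v\|_P^T.$$
\item If $q=\pm q_{n,\ell}$ is admissible, $0\in P$ and $q(P)\subset P'$, then
$$\|q^*v\|_P\le\|v\|_{P'}.$$
The inequality is strict if $n\ge3$ and $v$ is not affine.
\end{enumerate}
\end{mtheorem}
In the rest of this section, admissibility refers to this $\eps$.

\subsection{Thurston rigidity for compositions of power maps}\label{subsec:rigid}
Let $q_i$, $i\in\Z/d\Z$, be admissible maps of orders $\ell_i$, not all quadratic. For $c\in\R^d$ define a map on $d$ copies of the real line by
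$$f_c(x,i)=(q_i(x)+c_{i+1},\,i+1).$$
The return map to one copy is a multimodal map, which may have critical points of several different orders. For $d=1$ we get $|x|^\ell+c$ as a special case.

Suppose that $f_c$ is {\em critically finite}, that is, the union $P=\bigsqcup P_i$ of the orbits of the critical points $(0,i)$ is finite. Let $X$ be the space of tuples $h=(h_i)$ of strictly increasing maps $h_i\colon P_i\to\R$ with $h_i(0)=0$. {\em Thurston's pullback map} $\sigma\colon X\to X$ sends $h$ to the tuple $\hat h$ determined by
$$q_i(\hat h_i(x))=h_{i+1}(q_i(x)+c_{i+1})-h_{i+1}(c_{i+1}),\qquad\sgn\hat h_i(x)=\sgn x .$$
The inclusion $\iota\in X$ is a fixed point. We call $f_{c'}$ {\em combinatorially equivalent} to $f_c$ if some $h\in X$ conjugates $f_c|P$ to $f_{c'}|h(P)$. Such an $h$ is also a fixed point of $\sigma$.

\begin{theorem}\label{thm:rigid}
We have $\sigma^k(h)\to\iota$ for every $h\in X$. In particular, if $f_{c'}$ is combinatorially equivalent to $f_c$, then $c'=c$.
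\end{theorem}

\subsection{The lifting property and positive transversality}
Near each point of $P$ which is not critical, $f_c$ extends holomorphically. So $f_c$ is a marked map in the sense of \cite{LSvS}, and varying $c$ gives a holomorphic deformation. Its transfer operator $\mathcal A$ has the same non-zero eigenvalues as $D\sigma(\iota)$.

The {\em lifting property} asks that all successive lifts of a holomorphic motion of the postcritical set exist, and are uniformly bounded, over a common disc. {\em Positive transversality} asks that the Jacobian of the $d$ critical relations with respect to $c$, divided by the product of the derivatives along the corresponding critical value orbits, be positive. See \cite[Section 2]{LSvS} for these definitions.

\begin{theorem}\label{thm:lift}
At every critically finite parameter, the spectral radius of $\mathcal A$ is less than $1$. The lifting property and positive transversality both hold.
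\end{theorem}

By \cite[Example 4.1]{LSvS}, the polynomial in the next statement is $\det(I-t\mathcal A)$. In \cite[Theorem 1.3]{Sm} it is shown to be positive for $0\le t\le1$, for all $\ell>1$.

\begin{coro}
Let $k\ge2$ be an integer and $|\ell-2k|\le\eps(2k-2)$. If $0$ has least period $p$ for $f(x)=|x|^\ell+c$, then
$$\sum_{j=0}^{p-1}\frac{t^j}{Df^j(c)}\ne0\qquad\text{for all }t\in\C,\ |t|\le1 .$$
\end{coro}

\subsection{Pullback of quasisymmetric maps}
Let $h$ be an increasing homeomorphism of $\R$. Its {\em pullback} by $q+c$ is the increasing homeomorphism $\hat h$ with $q(\hat h(x))=h(q(x)+c)-h(c)$.

\begin{theorem}\label{thm:qs}
Suppose that $h$ extends to a $K$-quasiconformal homeomorphism of $\C$. Pull it back successively by any number of maps $q_i+c_i$, with $q_i$ admissible and $c_i\in\R$. Then the result extends to a $K^{C_0}$-quasiconformal homeomorphism of $\C$.
\end{theorem}

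\subsection{What is not proved}
One would like the lifting property for $|x|^\ell+c$ with every $\ell>1$, and we fall short of this. We have not computed $\eps$, and the admissible intervals leave gaps. In particular the proof gives nothing for non-integer $\ell$ near $2$, since a covering of degree two has no inner sheet from which to draw a gain.

\section{Organisation of this paper and outline of the proof}

In Section~\ref{sec:norm} we define the norm. A vector field of norm at most $1$ is represented by a Beltrami coefficient $\mu$ whose weighted mean squares are all at most $1$.

In Section~\ref{sec:lift} we lift $\mu$. In logarithmic coordinates the half-plane downstairs is a strip of height $\pi$, and the half-plane upstairs is a strip of height $\ell\pi$. If $\ell=n$, the classical lift fills the latter with $n$ reflected copies of the former. We keep the two outer copies and stretch the $n-2$ inner ones vertically. This changes only the imaginary part of $\mu$, and the resulting loss is quadratic in the distance from $\mu$ to $\pm1$.

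Section~\ref{sec:gain} contains the main estimate, which bounds this distance by the gain. If there is little gain, then $\mu$ is close to the phase of a holomorphic function. Since $\mu$ is symmetric in both boundary lines of an inner sheet, that function is nearly real on both lines. Hence it is close to a constant, or to an exponential. The exponential case accounts for only a small part of the weight.

The applications are proved in Section~\ref{sec:appl}. Integrals are with respect to area unless stated otherwise. We write $\zeta=x+iy$ and $S_\ell=\{0<y<\ell\pi\}$, and put $S=S_1$. We always assume $\eps\le1/20$.

\section{Weights and the norm}\label{sec:norm}

\begin{definition}
Let $\Omega\subsetneq\C$ be a simply connected domain with hyperbolic metric $\rho|dz|$ of curvature $-1$. A {\em weight} on $\Omega$ is a positive integrable function $W$ such that $\log(W/\rho^2)$ is $4$-Lipschitz in the hyperbolic metric.
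\end{definition}

We treat weights as area densities. So the notion is invariant under conformal and anticonformal maps. Sums and positive multiples of weights are weights.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item The restriction of a weight to a simply connected subdomain is a weight.
\item A positive integrable function on $S$ with $|\nabla\log W|\le3$ is a weight.
\item A weight on $S_\ell$ satisfies $|\partial_x\log W|\le4/s(y)$ and $|\nabla\log W|\le6/s(y)$, where $s(y)=\ell\sin(y/\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pick's inequality \cite{Pi} states that a univalent self-map $a_1z+a_2z^2+\cdots$ of the unit disc satisfies $|a_2|\le2|a_1|(1-|a_1|)$. Let $\Omega'\subset\Omega$ and $\kappa=\rho_\Omega/\rho_{\Omega'}\le1$. In invariant terms, the inequality says that the gradient of $\log\kappa$ has length at most $2(1-\kappa)$ in the metric of $\Omega'$. So the gradient of
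$$\log(W/\rho_{\Omega'}^2)=\log(W/\rho_\Omega^2)+2\log\kappa$$
has length at most $4\kappa+4(1-\kappa)=4$. This proves (1).

On $S_\ell$ we have $\rho=1/s$, and the Lipschitz condition reads
$$\big|s(y)\nabla\log W+(0,2\cos(y/\ell))\big|\le4 .$$
This gives (3). It also gives (2), since $3|\sin y|+2|\cos y|<4$.
\end{proof}

For a measurable function $\varphi\colon\HH\to\C$ define
\begin{equation}\label{norm}
\|\varphi\|=\frac12\inf_W\int_\HH\Big(\frac{|\varphi|^2}{W}+W\Big)=\inf_W\Big(\int_\HH W\int_\HH\frac{|\varphi|^2}W\Big)^{1/2},
\end{equation}
where $W$ runs over all weights. The two expressions agree because $W$ can be rescaled. Since $|\varphi|^2/W$ is convex and homogeneous in $(\varphi,W)$, this is a norm on the space where it is finite.

\begin{lemma}\label{lem:norm}
There is an absolute constant $C_0$ such that for every integrable holomorphic $\varphi$,
$$\int_\HH|\varphi|\le\|\varphi\|\le C_0\int_\HH|\varphi| .$$
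If $\varphi\ne0$, then the first infimum in \eqref{norm} is attained.
\end{lemma}
\begin{proof}
The lower bound is clear. For the upper bound, let $d_\HH$ be the hyperbolic distance and put
$$W(z)=C\rho(z)^2\int_\HH e^{-3d_\HH(z,\cdot)}|\varphi| .$$
Then $\log(W/\rho^2)$ is $3$-Lipschitz. By the mean value inequality, $W\ge|\varphi|$ for a suitable absolute $C$. Since $e^{-3d_\HH(z,\cdot)}$ is integrable for hyperbolic area, $\int W\le C_0\int|\varphi|$.

Along a minimising sequence, $\int W$ and $\int|\varphi|^2/W$ are bounded. By the Lipschitz condition, $\log W$ is then locally bounded and equicontinuous. By Fatou's lemma, any limit is a minimising weight.
\end{proof}

We now define
$$\|v\|_P=\sup\{\langle v,\varphi\rangle:\ \varphi\in\mathcal Q(P),\ \|\varphi\|\le1\}.$$
The space $\mathcal Q(P)$ has a basis which depends continuously on $P$ in $L^1$. So part (1) of the Main Theorem follows from Lemma~\ref{lem:norm} and the invariance of the class of weights.

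\begin{lemma}\label{lem:dual}
If $\|v\|_P\le1$, then there is a measurable $\mu$ on $\HH$ such that $\langle v,\varphi\rangle=\re\int_\HH\mu\varphi$ for all $\varphi\in\mathcal Q(P)$, and
\begin{equation}\label{mu}
\int(1-|\mu|^2)W\ge0\qquad\text{for every weight }W.
\end{equation}
\end{lemma}
\begin{proof}
By the Hahn--Banach theorem, extend $\langle v,\cdot\rangle$ to a real linear functional of norm at most $1$ on all functions with $\|\varphi\|<\infty$. By \eqref{norm}, its restriction to $L^2(1/W)$ has the form $\re\int\mu_W\varphi$, where $\int|\mu_W|^2W\le\int W$. Testing on bounded functions with compact support shows that $\mu_W$ does not depend on $W$. Finally, every $\varphi\in\mathcal Q(P)$ lies in some $L^2(1/W)$.
\end{proof}

\section{Lifting a Beltrami coefficient}\label{sec:lift}

By affine invariance it is enough to consider $q=q_{n,\ell}$. Fix $v$ with $\|v\|_{P'}=1$, and fix a non-zero $\varphi=\sum a_\xi/(z-\xi)\in\mathcal Q(P)$. Let $\mu$ represent $v$ as in Lemma~\ref{lem:dual}, and let $W$ be a minimising weight for $\varphi$. We have to show that $\langle q^*v,\varphi\rangle\le\|\varphi\|$, with strict inequality if $n\ge3$.

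\subsection{Logarithmic coordinates}
For $\xi\in P\setminus\{0\}$ put $b_\xi=a_\xi\xi/\ell$, so that $\sum b_\xi=0$. Since $q'(\xi)=\ell q(\xi)/\xi$, we have $\langle q^*v,\varphi\rangle=\langle v,\psi\rangle$, where
$$\psi(z)=\sum_{\xi\ne0}\frac{b_\xi}{q(\xi)}\Big(\frac1{z-q(\xi)}-\frac1z\Big)\in\mathcal Q(P').$$
We use the coordinate $\zeta=\ell\log z\in S_\ell$ for $\varphi$ and $W$, and the coordinate $\zeta=\log z\in S$ for $\psi$ and $\mu$. We keep the names $W$ and $\mu$. The two quadratic differentials become
$$\Phi(\zeta)=\frac1\ell\sum b_\xi\frac{e^{\zeta/\ell}}{e^{\zeta/\ell}-\xi},\qquad\Psi(\zeta)=\sum b_\xi\frac{e^\zeta}{e^\zeta-q(\xi)} .$$
Both are real on the boundary of their strips and decay exponentially as $x\to\pm\infty$. Each $\xi$ contributes a boundary pole with residue $b_\xi$, at $\ell\log\xi$ and at $\log q(\xi)$ respectively. We have
\begin{equation}\label{pair}
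\langle q^*v,\varphi\rangle=\re\int_S\mu\Psi,\qquad2\|\varphi\|=\int_{S_\ell}\Big(\frac{|\Phi|^2}W+W\Big).
\end{equation}

\subsection{The vector field associated to $\mu$}
Extend $\mu$ to $\C$ by $\mu(\bar\zeta)=\overline{\mu(\zeta)}$ and $\mu(\zeta+2\pi i)=\mu(\zeta)$. Then \eqref{mu} holds on each {\em sheet}
$$\Sigma_j=\{j\pi<y<(j+1)\pi\},$$
for every weight on that sheet. Applying it to $e^{-|x-k|}$ shows that the $L^2$ norm of $\mu$ on any unit square is bounded by an absolute constant.

Write $\mu=\sum_{r\in\Z}\mu_r(x)e^{iry}$. By symmetry the functions $\mu_r$ are real. Define $V=\sum u_r(x)e^{iry}$, where $u_0=2\int_0^x\mu_0(t)\,dt$ and
$$u_r=-2\int_x^\infty e^{r(x-t)}\mu_r(t)\,dt\ \ (r>0),\qquad u_r=2\int_{-\infty}^xe^{r(x-t)}\mu_r(t)\,dt\ \ (r<0).$$
Then $u_r'-ru_r=2\mu_r$, which says that $\bar\partial V=\mu$. The function $V$ has the same symmetries as $\mu$. In particular it is real on the lines $y\in\pi\Z$. Put $V^\circ=V-u_0$.

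\begin{lemma}\label{lem:korn}
If $w(x)>0$ and $|(\log w)'|\le8/5$, then
$$\int_S|\nabla V^\circ|^2w\le C\int_S|\mu-\mu_0|^2w$$
with an absolute constant $C$.
\end{lemma}
\begin{proof}
Let $r\ne0$. After conjugation by $\sqrt w$, the kernel of $\mu_r\mapsto u_r$ is bounded by the one-sided convolution kernel $2e^{-(|r|-4/5)|x-t|}$. So $\|ru_r\|\le10\|\mu_r\|$ and $\|u_r'\|\le12\|\mu_r\|$ in $L^2(w\,dx)$. Now sum the squares over $r$.
\end{proof}

\subsection{The lift}
We call $\Sigma_0$ and $\Sigma_{n-1}$ the {\em outer} sheets, and $\Sigma_1,\dots,\Sigma_{n-2}$ the {\em inner} sheets. Let $A\colon S_n\to S_\ell$, $A(x+iy)=x+i\tau(y)$, be the homeomorphism with $\tau'=1$ on the outer sheets and $\tau'=(\ell-2)/(n-2)$ on the inner ones. By \eqref{adm}, $|\tau'-1|\le\eps$.

Write $V=V_1+iV_2$, and define $\tilde V$ and $\tilde\mu$ on $S_\ell$ by
$$\tilde V\circ A=V_1+i\tau'V_2,\qquad\tilde\mu=\bar\partial\tilde V .$$
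Since $V_2$ vanishes on the lines where $\tau'$ jumps, $\tilde V$ lies in $W^{1,2}_{\rm loc}$. Put $\hat\mu=\tilde\mu\circ A$. Then
\begin{align*}
2\mu&=(\partial_xV_1-\partial_yV_2)+i(\partial_xV_2+\partial_yV_1),\\
2\hat\mu&=(\partial_xV_1-\partial_yV_2)+i(\tau'\partial_xV_2+\partial_yV_1/\tau').
\end{align*}
So $\hat\mu=\mu$ on the outer sheets. On the inner sheets the real parts agree, and the imaginary parts involve only $V^\circ$. Therefore
\begin{equation}\label{loss}
|\hat\mu-\mu|\le C\eps|\nabla V^\circ|,\qquad|\hat\mu|^2-|\mu|^2\le C\eps|\nabla V^\circ|^2 .
\end{equation}

\begin{lemma}\label{lem:stokes}
$\re\int_{S_\ell}\tilde\mu\Phi=\re\int_S\mu\Psi$.
\end{lemma}
\begin{proof}
Suppose first that $\mu|S$ has compact support in $S$. Then $V$ and $\tilde V$ are bounded for large $|x|$, holomorphic near the boundary of their strips, and real on it. Apply Stokes' theorem to $V\Psi$ and to $\tilde V\Phi$, indenting the contours at the poles. Only the half residues contribute to the real parts, so
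$$\re\int_S\mu\Psi=-\frac\pi2\sum b_\xi V(\log q(\xi)),\qquad\re\int_{S_\ell}\tilde\mu\Phi=-\frac\pi2\sum b_\xi\tilde V(\ell\log\xi).$$
Now $\tilde V(x)=V(x)$ and $\tilde V(x+i\ell\pi)=V(x+in\pi)$. As $V$ has period $2\pi i$ and $q(\xi)$ has sign $(\sgn\xi)^n$, the two sums agree.

In general, restrict $\mu$ to compact sets exhausting $S$ and pass to the limit. On $S$ and on the outer sheets we use dominated convergence. The functions $\mu\Psi$ and $\tilde\mu\Phi$ are integrable there by \eqref{mu}, Lemma~\ref{lem:weights}(1) and the Cauchy--Schwarz inequality. On the image of the inner sheets, $|\Phi|$ is at most a multiple of $e^{-|x|/\ell}$. There we use Lemma~\ref{lem:korn} with $w=e^{-|x|/\ell}$.
\end{proof}

\subsection{Gain and loss}
Put $\nu=\overline\Phi/W$ on $S_\ell$, and $\omega=\tau'\cdot W\circ A$ on $S_n$. By Lemma~\ref{lem:weights}(1), $\omega$ is a weight on each outer sheet. If $n\ge3$, then $\ell\ge2.95$. So on the image of the inner sheets we have $s(y)\ge\ell\sin(\pi/\ell)>5/2$. By Lemma~\ref{lem:weights}(3),
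\begin{equation}\label{inner}
|\partial_x\log\omega|\le8/5,\qquad|\nabla\log\omega|\le13/5\qquad\text{on the inner sheets.}
\end{equation}
Hence $\omega$ is a weight on these sheets too. Define
$$\Delta_j=\int_{\Sigma_j}(1-|\mu|^2)\omega,\qquad G_j=\int_{\Sigma_j}|\hat\mu-\nu\circ A|^2\omega,\qquad D_j=\int_{\Sigma_j}|\nabla V^\circ|^2\omega .$$
By \eqref{mu}, $\Delta_j\ge0$ for $0\le j\le n-1$. For an inner sheet, $D_j$ is finite by Lemma~\ref{lem:korn}.

\begin{prop}\label{prop:gain}
There is an absolute constant $C$ such that, if $\eps$ is below an absolute bound, then
$$D_j\le C(\Delta_j+G_{j-1}+G_j+G_{j+1})\qquad(1\le j\le n-2).$$
\end{prop}

We prove this in the next section.

\begin{proof}[Proof of the Main Theorem]
Integrate the identity
$$2\re(\tilde\mu\Phi)=\frac{|\Phi|^2}W+|\tilde\mu|^2W-|\tilde\mu-\nu|^2W$$
over $S_\ell$. By \eqref{pair}, \eqref{loss} and Lemma~\ref{lem:stokes},
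$$2\langle q^*v,\varphi\rangle\le2\|\varphi\|-\sum_{j=0}^{n-1}(\Delta_j+G_j)+C\eps\sum_{j=1}^{n-2}D_j .$$
For small $\eps$, Proposition~\ref{prop:gain} gives
$$\langle q^*v,\varphi\rangle\le\|\varphi\|-\frac14\sum_{j=0}^{n-1}(\Delta_j+G_j).$$
This proves the weak inequality.

Suppose that $n\ge3$ and that the last sum is zero. Then $D_1=0$, so $\hat\mu=\mu=\mu_0$ is real on $\Sigma_1$. Since $G_1=0$, the function $\Phi$ is real on an open set. Hence it is constant, and it is zero because it decays. This contradicts $\varphi\ne0$. So $\langle q^*v,\varphi\rangle<\|\varphi\|$. Since $\mathcal Q(P)$ has finite dimension, $\|q^*v\|_P<1$.
\end{proof}

\section{The gain on an inner sheet}\label{sec:gain}

In this section $C$ denotes absolute constants. Fix an inner sheet $\Sigma=\Sigma_j$. Translate both strips vertically so that $\Sigma=\{0<y<\pi\}$ and $A$ fixes the real axis. Then $\mu$ is symmetric in the lines $y=0$ and $y=\pi$. Put
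$$\Sigma^+=\{-\pi/2<y<3\pi/2\},\qquad w(x)=W(x).$$
On $\Sigma^+$ we have $|A(\zeta)-\zeta|\le C\eps$. By Lemma~\ref{lem:weights}(3) and \eqref{inner}, we have $|\nabla\log W|\le6$ on $A(\Sigma^+)$, and $|(\log w)'|\le8/5$. So $W$ on $A(\Sigma^+)$ and $\omega$ on $\Sigma^+$ are comparable to $w(x)$.

\subsection{Local quantities}
For $k\in\Z$ let $B_k=\Sigma^+\cap\{|x-k|<1\}$. Define
$$\beta_k=\min_\pm\|\mu\mp1\|_{L^2(B_k)},\qquad\delta_k=\sup_\chi\frac1{w(k)}\int_\Sigma(1-|\mu|^2)\chi\omega .$$
Here $\chi$ runs over the real Lipschitz functions on $\Sigma$ which vanish for $|x-k|\ge1$ and satisfy $|\chi|,|\nabla\chi|\le1$. Put
$$E_k^2=\delta_k+\|\mu-\nu\circ A\|_{L^2(B_k)}^2 .$$
Recall that $\|\mu\|_{L^2(B_k)}\le C$. So $\beta_k\le C$.

\begin{lemma}\label{lem:sums}
We have $D_j\le C\sum_kw(k)\beta_k^2$ and
$$\sum_kw(k)E_k^2\le C(\Delta_j+G_{j-1}+G_j+G_{j+1}+\eps^2D_j).$$
\end{lemma}
\begin{proof}
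A vertical segment in $\Sigma^+$ is a full period of $\mu$, and $\mu_0(x)$ is the constant closest to $\mu$ in $L^2$ on it. So the first inequality follows from Lemma~\ref{lem:korn}.

For each $k$ take a function $\chi_k$ as in the definition of $\delta_k$, and put $\chi=\frac18\sum\chi_k$. Then $|\chi|,|\nabla\chi|\le1/4$. By \eqref{inner} and Lemma~\ref{lem:weights}(2), $(1-\chi)\omega$ is a weight on $\Sigma$. So \eqref{mu} gives $\int_\Sigma(1-|\mu|^2)\chi\omega\le\Delta_j$, and hence $\sum w(k)\delta_k\le8\Delta_j$. The other part of $E_k^2$ is estimated by the first inequality in \eqref{loss}, since $|\nabla V^\circ|$ is symmetric in the boundary lines of $\Sigma$.
\end{proof}

\subsection{The local estimate}
\begin{lemma}\label{lem:local}
There are absolute constants $L\in\mathbb N$ and $C_1$ such that, for all sufficiently small $\eps$ and all $k$,
$$w(k)\beta_k^2\le C_1\max_{|m-k|\le L}w(m)E_m^2+\frac12\max_{|m-k|\le L}w(m)\beta_m^2 .$$
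\end{lemma}
\begin{proof}
We may take $k=0$. Let $E$ and $\beta$ be the maxima of $E_m$ and $\beta_m$ over $|m|\le L$. We shall choose $L$ large, and then $\eta\in(0,1)$ and $\eps$ small. The constants $C$ do not depend on these choices. If $E\ge\eta$, the claim holds with $C_1=Ce^{8L/5}/\eta^2$. So assume $E<\eta$.

\smallskip
{\em Step 1: $\mu$ is close to the phase of $\overline\Phi$.}
For $|m|\le L$ we have $\|\nu\circ A\|_{L^2(B_m)}\le C$. Thus the holomorphic function $\Phi/w(m)$ is bounded in $L^2(A(B_m))$. By interior estimates, $|\nu|$ and $|\nabla\nu|$ are at most $C$ on compact parts of these boxes, and in particular on
$$R=\{|x|\le L+\tfrac12,\ -\pi/3\le y\le4\pi/3\}.$$
Let $g=1-|\nu\circ A|^2$. Let $\phi(x)$ be a fixed smooth cutoff which equals $1$ for $|x-m|\le1/2$ and vanishes for $|x-m|\ge3/4$. Then $\chi=\phi^2g/C$ is allowed in the definition of $\delta_m$. Moreover, on the support of $\phi$ in $\Sigma$,
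$$\big||\mu|^2-|\nu\circ A|^2\big|\le|\mu-\nu\circ A|^2+C|\mu-\nu\circ A| .$$
It follows that
$$\|\phi g\|_{L^2(\Sigma)}^2\le C\delta_m+CE_m^2+CE_m\|\phi g\|_{L^2(\Sigma)},$$
so $\|\phi g\|_{L^2(\Sigma)}\le CE$.

Hence $|\mu|$ is within $CE$ of $1$ in $L^2(\Sigma\cap\{|x-m|<1/2\})$. By symmetry this remains true with $\Sigma^+$ in place of $\Sigma$, and so it also holds there for $|\nu\circ A|$. As $\nu$ is Lipschitz and $\eta$ is small, $1/2\le|\nu|\le2$ on $R$.

So $\Phi$ has no zeros in $R$. The function $\theta=-\arg\Phi$ is harmonic there, and $|\nabla\theta|\le C$. Call the intersection of a region with $\{|x-m|<1/2\}$ a {\em column} of that region. We have shown that
\begin{equation}\label{phase}
\|\mu-e^{i\theta\circ A}\|_{L^2}\le CE\quad\text{on each column of }A^{-1}(R).
\end{equation}

\smallskip
{\em Step 2: the gradient of $\theta$.}
Let $\gamma$ be the supremum of $|\nabla\theta|$ over $\{|x|\le L,\ -\pi/4\le y\le5\pi/4\}$. We claim that
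\begin{equation}\label{gamma}
\gamma\le C\min(1,E+\beta).
\end{equation}
This is clear unless $E+\beta$ is small. By \eqref{phase}, $\|\sin\theta\|_{L^2}\le C(E+\beta)$ on each column of $R$. If $E+\beta$ is small, the Lipschitz bound forces $\theta$ to stay near a single multiple of $\pi$ on $R$. The difference is then at most $C(E+\beta)$ in $L^2$ on each column. Now \eqref{gamma} follows from the interior estimate for harmonic functions.

\smallskip
{\em Step 3: the two lines of symmetry.}
Put $E'=E+\eps\gamma$. On $\{|x|\le L,\ -\pi/6\le y\le7\pi/6\}$ we may replace $\theta\circ A$ by $\theta$ in \eqref{phase}, if we replace $E$ by $E'$. Since $\mu(\bar\zeta)=\overline{\mu(\zeta)}$, we get
$$\big\|e^{i(\theta(\zeta)+\theta(\bar\zeta))}-1\big\|_{L^2}\le CE'\quad\text{on each column of }\{|x|\le L,\ |y|\le\pi/6\}.$$
The function $\theta(\zeta)+\theta(\bar\zeta)$ is harmonic and Lipschitz, and $E'$ is small. As in Step 2, there is an integer $a$ with $|\theta(x)-\pi a|\le CE'$ for $|x|\le L-1$. In the same way, there is an integer $a'$ with $|\theta(x+i\pi)-\pi a'|\le CE'$ for $|x|\le L-1$.

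Consider the harmonic function
$$u=\theta-\pi a-(a'-a)y$$
on $[-L+1,L-1]\times[0,\pi]$. It is at most $CE'$ in absolute value on the horizontal sides. Since $|a'-a|\le\gamma+CE'$, it is at most $C(E'+\gamma)$ on the vertical sides. The harmonic measure of the vertical sides is at most $Ce^{|x|-L}$, so
\begin{equation}\label{max}
|u(x+iy)|\le CE'+C\gamma e^{|x|-L}.
\end{equation}

\smallskip
{\em Case 1: $a'=a$.} By \eqref{phase}, \eqref{gamma}, \eqref{max} and the symmetry of $\mu$,
$$\beta_0\le CE+C(\eps+e^{-L})\beta .$$
Since $w(0)\le e^{8L/5}w(m)$ for $|m|\le L$, we obtain
$$w(0)\beta_0^2\le Ce^{8L/5}\max_{|m|\le L}w(m)E_m^2+C(\eps^2+e^{-2L})e^{8L/5}\max_{|m|\le L}w(m)\beta_m^2 .$$
The last coefficient is at most $1/2$ if $L$ is large and $\eps$ is then small.

\smallskip
{\em Case 2: $a'\ne a$.} Every vertical segment of $\Sigma$ with $|x|\le L/2$ contains a point where $|\sin\theta|=1$. By the Lipschitz bound and \eqref{phase}, $\beta_m\ge1/C$ for $|m|\le L/2$.

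On the segment $y=\pi/2$, $|x|\le L/2$, \eqref{max} gives
$$|\nabla u|\le C(\eta+\eps+e^{-L/2})\le1/2 .$$
So $|\partial_y\theta|\ge1/2$ there. By the Cauchy--Riemann equations, $|\partial_x\log|\Phi||\ge1/2$ along this segment. By Step 1, $|\Phi|$ is comparable to $w$. Hence $w(m)\ge e^{L/4}w(0)/C$ for one of $m=\pm\lfloor L/2\rfloor$. For this $m$,
$$w(0)\beta_0^2\le Ce^{-L/4}w(m)\beta_m^2,$$
and the coefficient is at most $1/2$ for large $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
The sequence $w(k)\beta_k^2$ is bounded, because $W$ is integrable. So we can iterate Lemma~\ref{lem:local} to get
$$w(k)\beta_k^2\le C_1\sum_{r\ge0}2^{-r}\max_{|m-k|\le(r+1)L}w(m)E_m^2 .$$
Summing over $k$ gives $\sum w(k)\beta_k^2\le C\sum w(k)E_k^2$, where $C$ is absolute now that $L$ and $C_1$ are fixed. By Lemma~\ref{lem:sums},
$$D_j\le C(\Delta_j+G_{j-1}+G_j+G_{j+1}+\eps^2D_j).$$
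Since $D_j$ is finite, the last term can be absorbed when $\eps$ is small.
\end{proof}

\section{Applications to rigidity and transversality}\label{sec:appl}

For a finite set $P\subset\R$, let $Y(P)$ be the space of increasing embeddings $P\to\R$ modulo increasing affine maps. It is a point if $\#P\le2$. Otherwise it is a component of the fixed set of complex conjugation in the Teichm\"uller space of $\C\setminus P$. Teichm\"uller space is proper and has unique geodesics; see \cite{Hu}. So $Y(P)$ is closed in it, and contains the geodesic between any two of its points.

The seminorms of the Main Theorem define a continuous Finsler metric on $Y(P)$. It is equivalent to the Teichm\"uller metric, so its closed balls are compact.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
If $P_{i+1}=\{0\}$, then $P_i=\{0\}$. In that case $X$ is a point, so we may assume $\#P_i\ge2$ for all $i$.

The map $\sigma$ induces maps $Y(P_{i+1})\to Y(P_i)$. After the critical value is translated to $0$, the derivative of such a map is $q_i^*$. Some $q_i$ is not quadratic. So by the Main Theorem, the map induced by $\sigma^d$ on each $Y(P_i)$ has derivative of norm less than $1$ at every point. On a closed ball around $[\iota_i]$ this bound is uniform, by compactness. Hence $[\sigma^k(h)_i]\to[\iota_i]$ for every $h$ and $i$.

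It remains to control the scales. Put $t_i(h)=\log(\diam h_i(P_i)/\diam P_i)$. By the homogeneity of $q_i$,
$$t_i(\sigma h)=t_{i+1}(h)/\ell_i+r_i([h_{i+1}]),$$
where $r_i$ is continuous and $r_i([\iota_{i+1}])=0$. Since $\ell_i>1$, we get $t_i(\sigma^kh)\to0$. So $\sigma^k(h)\to\iota$. In particular $\iota$ is the only fixed point, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The vector fields which are linear on each $P_i$ form an invariant subspace of $D\sigma(\iota)$. On it the eigenvalues have modulus $(\prod\ell_i)^{-1/d}<1$. On the quotient, $D\sigma(\iota)^d$ is a strict contraction, by the previous proof. So the spectral radius of $D\sigma(\iota)$ is less than $1$.

The operator $\mathcal A$ is given by the same formula as $D\sigma(\iota)$, and its image consists of fields which vanish at the critical points. So it has the same non-zero eigenvalues. By \cite[Lemma 5.3]{LSvS}, a spectral radius less than $1$ implies the lifting property.

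By \cite[Corollary 4.3]{LSvS}, positive transversality holds for a real deformation if two conditions are met. The spectrum of $\mathcal A$ must lie in $\{|t|\le1\}\setminus\{1\}$, and every cycle in $P$ without critical points must be repelling. We have proved the first condition. The second follows from Singer's theorem \cite[Section II.6]{MS}. Indeed, $f_c$ has negative Schwarzian derivative away from its critical points, and points near infinity escape. So a non-repelling cycle without critical points would attract an infinite critical orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qs}]
Let $\hat h$ be the final pullback, and let $P\subset\R$ be finite. Push $P$ forward through the maps $q_i+c_i$, adding the critical point at each stage. We obtain a finite set $P'$. The inclusion and $h|P'$ are joined in $Y(P')$ by a geodesic of Teichm\"uller length at most $\frac12\log K$.

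Pull this path back to $Y(P)$. It then joins the inclusion to $\hat h|P$. By the Main Theorem, its length in our metric has not increased. So its Teichm\"uller length is at most $\frac{C_0}2\log K$. Hence some $K^{C_0}$-quasiconformal homeomorphism of $\C$ agrees with $\hat h$ on $P$. Let $P$ increase to a dense subset of $\R$ and take a limit.
\end{proof}

\begin{thebibliography}{LSvS}
\bibitem[BR]{BR} M. Benedicks and A. Rodrigues, {\em Topological entropy for power-law unimodal maps}, arXiv:2605.12238.
\bibitem[CS]{CS} J. Cruz and D. Smania, {\em Renormalization for critical orders close to $2N$}, arXiv:1001.1271.
\bibitem[DH]{DH} A. Douady and J.H. Hubbard, {\em A proof of Thurston's topological characterization of rational functions}, Acta Math. {\bf 171} (1993), 263--297.
\bibitem[GY]{GY} I. Gorbovickis and M. Yampolsky, {\em Renormalization for unimodal maps with non-integer exponents}, arXiv:1702.01214.
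\bibitem[Hu]{Hu} J.H. Hubbard, {\em Teichm\"uller theory and applications to geometry, topology, and dynamics}, Vol.~1, Matrix Editions, 2006.
\bibitem[LLW]{LLW} Z. Li, M. Lu and T. Wang, {\em An inequality in real Milnor--Thurston monotonicity problem}, arXiv:2412.18520.
\bibitem[LSvS]{LSvS} G. Levin, W. Shen and S. van Strien, {\em Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps}, arXiv:1902.06732.
\bibitem[MS]{MS} W. de Melo and S. van Strien, {\em One-dimensional dynamics}, Springer, 1993.
\bibitem[MT]{MT} J. Milnor and W. Thurston, {\em On iterated maps of the interval}, Lecture Notes in Math. {\bf 1342}, Springer, 1988, 465--563.
\bibitem[Pi]{Pi} G. Pick, {\em \"Uber die konforme Abbildung eines Kreises auf ein schlichtes und zugleich beschr\"anktes Gebiet}, S.-B. Kaiserl. Akad. Wiss. Wien {\bf 126} (1917), 247--263.
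\bibitem[Sm]{Sm} D. Smania, {\em Monotonicity of entropy and density of hyperbolicity for $|x|^\ell+c$ with real critical order $\ell>1$}, arXiv:2612.28929.
\bibitem[Su]{Su} D. Sullivan, {\em Bounds, quadratic differentials, and renormalization conjectures}, AMS Centennial Publications, Vol.~II, 1992, 417--466.
\bibitem[Ts]{Ts} M. Tsujii, {\em A simple proof for monotonicity of entropy in the quadratic family}, Ergodic Theory Dynam. Systems {\bf 20} (2000), 925--933.
\end{thebibliography}

\end{document}
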